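\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\eHK}{e_{\mathrm{HK}}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem*{knowntheorem}{Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Hilbert--Kunz multiplicity characterises the simple singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $R$ be an unmixed local ring of dimension $d\geq 3$ and characteristic $p\geq 7$, with algebraically closed residue field. We prove that the Hilbert--Kunz multiplicity of $R$ is at most that of the $d$-dimensional $E_8$ singularity if and only if $R$ is regular or a hypersurface singularity of type $A_n$, $D_n$ ($n\leq\infty$), $E_6$, $E_7$ or $E_8$.
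\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Let $(R,\m,k)$ be a Noetherian local ring of characteristic $p>0$ and dimension $d$, and let $q$ run over the powers of $p$. The Hilbert--Kunz multiplicity \cite{Kun69,Mon83} is
\[
\eHK(R)=\lim_{q\to\infty} q^{-d}\,\ell(R/\m^{[q]}).
\]
We call $R$ unmixed if all associated primes of $\widehat R$ have dimension $d$. Among such rings, the value $1$ is taken only by the regular ones \cite{WY00}, and a basic problem is to identify the singularities whose value is close to $1$. Watanabe and Yoshida solved it for surfaces: the singularities with $\eHK(R)<2$ are the $F$-rational double points \cite{WY00,WY01}. When $k=\bar k$ and $p\geq7$, these are the $ADE$ singularities, and $E_8$ has the largest value.

In higher dimension, work has concentrated on the first entry of the list. Let $R_{p,d}$ and $S_{p,d}$ be the $d$-dimensional $A_1$ and $A_2$ singularities. The Watanabe--Yoshida conjecture \cite{WY05} predicts that $\eHK(R)\geq\eHK(R_{p,d})$ for every unmixed singular $R$, and its strong form predicts that equality characterises $A_1$. The literature contains the following.

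\begin{knowntheorem}
Let $p>2$, $d\geq 2$ and $k=\bar k$, and let $R$ be unmixed and singular.
\begin{enumerate}
\item The strong conjecture holds if $d\leq7$ or $e(R)\leq5$ \textup{(\cite{WY05,AE13,AC24,CR25})}.
\item If $R$ is a complete intersection not of type $A_1$, then $\eHK(R)\geq\eHK(S_{p,d})>\eHK(R_{p,d})$ \textup{(\cite{ES05,CR25})}.
\end{enumerate}
\end{knowntheorem}

Castillo-Rey asked in \cite{CR25} whether (2) holds for all unmixed rings. The behaviour of $\eHK(R_{p,d})$ in $p$ has since been settled by Meng \cite{Men25,Men26}, and the limits as $p\to\infty$ for all $ADE$ singularities are computed in \cite{CR26}.

The aim of this paper is to extend the whole two-dimensional classification to every dimension. Write $Q_m$ for a sum of $m$ squares of new variables. We say that $R$ is a \emph{simple singularity} if $\widehat R$ is the hypersurface defined by $g(x,y)+Q_{d-1}$, where $g$ is one of
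\begin{gather*}
A_n:\ x^2+y^{n+1}\ (n\geq1),\qquad A_\infty:\ x^2,\qquad
D_n:\ x^2y+y^{n-1}\ (n\geq4),\qquad D_\infty:\ x^2y,\\
E_6:\ x^3+y^4,\qquad E_7:\ x^3+xy^3,\qquad E_8:\ x^3+y^5.
\end{gather*}
We include the non-isolated types $A_\infty$ and $D_\infty$, as in the classification of hypersurfaces of countable Cohen--Macaulay type \cite{BGS87}. Denote by $E_{8,d}$ the $E_8$ singularity of dimension $d$.

\begin{maintheorem}\label{A}
Let $(R,\m,k)$ be an unmixed local ring of dimension $d\geq3$ and characteristic $p\geq7$, with $k$ algebraically closed. Then
\[
\eHK(R)\leq\eHK(E_{8,d})\quad\Longleftrightarrow\quad R\text{ is regular or a simple singularity.}
\]
\end{maintheorem}

The ring is not assumed to be Cohen--Macaulay, normal or an isolated singularity. The bottom of the list can be ordered further.

\begin{maincorollary}\label{B}
Let $R$ be as in Theorem \ref{A}.
\begin{enumerate}
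\item $\eHK(R)\leq\eHK(R_{p,d-1})$ if and only if $R$ is regular or of type $A_n$, $1\leq n\leq\infty$.
\item If $R$ is singular and not of type $A_1$, then $\eHK(R)\geq\eHK(S_{p,d})>\eHK(R_{p,d})$.
\item For fixed $p$ and $d$, the values of $\eHK(R)$ in $[1,\eHK(E_{8,d})]$ form a well-ordered set.
\end{enumerate}
\end{maincorollary}

For $p\geq7$, part (2) answers Castillo-Rey's question and contains the strong conjecture.

The difficulty in Theorem \ref{A} is to exclude rings that are not hypersurfaces. They need not deform to hypersurfaces, which the method of \cite{ES05,CR25} requires, and the volume estimates of \cite{WY05,AE13} become too weak as $d$ grows. Instead we bound $\eHK(R)$ from below by lengths computed at \emph{smooth} points of $\operatorname{Spec}R$ near the closed point. The functions whose colengths we measure are tangent to $\operatorname{Spec}R$ at those points. Depending on the position of four points in a general fibre of a Noether normalisation, we find either a function of order three or a pair of functions of order two. Either one forces $\eHK(R)>\eHK(E_{8,d})$. Roots of generators of $\m$, which underlie this argument, were used earlier in the radical extensions of \cite{AE08,AE13}.

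The paper is organised as follows. Section \ref{s1} collects the tools on $h$-functions. Section \ref{s2} estimates $\eHK(E_{8,d})$ and proves Theorem \ref{A} for hypersurfaces. Section \ref{s3} gives lower bounds for the two local models just mentioned. Section \ref{s4} transfers them to arbitrary rings with $d\geq6$ and $e(R)\geq4$. Section \ref{s5} treats the remaining cases and completes the proofs.

\section{The $h$-function and the addition of squares}\label{s1}

Throughout, $p\geq7$ and
\[
\theta=\frac{\pi}{2p},\qquad \rho=\frac1{p\sin\theta},\qquad \beta_d=\frac23\,\rho^{\,d-3}.
\]
As $p$ grows, $\rho$ decreases and $\rho\cos\theta$ increases. Hence $2/\pi<\rho<0.642$ and $\rho\cos\theta>0.6258$, and
\begin{equation}\label{beta}
\beta_3=\tfrac23,\quad \beta_4<0.428,\quad \beta_5<0.275,\quad \beta_6<0.1765,\quad \beta_7<0.1133,\quad \beta_8<0.0728.
\end{equation}
We will see that $\eHK(E_{8,d})\leq1+\beta_d$.

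\subsection{Definitions}

The following function is studied in \cite{BST13,Men25}.

\begin{definition}
For a local ring $(S,\n)$ of dimension $n$, elements $f_1,\dots,f_c\in\n$ and $t\in[0,1]$, put
\[
h_{f_1,\dots,f_c}(t)=\liminf_{q\to\infty}q^{-n}\,\ell\bigl(S/(\n^{[q]},f_1^{\lceil tq\rceil},\dots,f_c^{\lceil tq\rceil})\bigr).
\]
\end{definition}

For a module $N$ of finite length, $j\mapsto\ell(N/f^jN)$ is concave. So for $t>0$, changing the exponents by bounded amounts does not change $h$. Concavity and Kunz's inequality $\ell(S/\n^{[q]})\geq q^n$ also give
\begin{equation}\label{trivial}
\ell\bigl(S/(\n^{[q]},f_1^b,\dots,f_c^b)\bigr)\geq q^n(b/q)^c\qquad(0\leq b\leq q).
\end{equation}

In Sections \ref{s1}--\ref{s3}, $S$ is a power series ring over a field. Extending the field changes no length, so we take it algebraically closed. Colengths of ideals containing $\n^{[q]}$ are coranks of matrices. Hence adding terms with transcendental coefficients to the $f_i$ does not increase $h$. Nor does it increase $\eHK(S/(f_1,\dots,f_c))$, provided the dimension is unchanged. We refer to this as \emph{semicontinuity} (cf.\ \cite{ES05}).

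Let $U_1,U_2,\dots$ be independent uniform random variables on $[-1,1]$, and put
\[
H_{m_1,\dots,m_n}(t)=\Pr\Bigl(\Bigl|\sum_i \frac{U_i}{m_i}\Bigr|\leq t\Bigr),\qquad
v^{(n)}_s=\operatorname{vol}\Bigl\{u\in[0,1]^n:\sum_i u_i\leq s\Bigr\}=\sum_{j=0}^{\lfloor s\rfloor}\frac{(-1)^j(s-j)^n}{j!\,(n-j)!}.
\]
The next lemma is the volume estimate of \cite{WY05} in our setting.

\begin{lemma}\label{volume}
Let $S=k[[z_1,\dots,z_n]]$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $f$ has order at least $1$ for the weights $\deg z_i=1/m_i$, then $h_f\geq H_{m_1,\dots,m_n}$.
\item If $f_1,\dots,f_c\in\n^2$, then $h_{f_1,\dots,f_c}(\frac12)\geq v^{(n)}_s-c\,v^{(n)}_{s-1}$ for $1\leq s\leq n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Truncate $S/\n^{[q]}$ in weighted degrees at least $sq$. In the quotient, an element of order at least $tq$ generates an ideal whose length is at most the number of monomials of $S/\n^{[q]}$ of degree less than $(s-t)q$. This gives (b). For (a), take $s=\frac12(t+\sum 1/m_i)$.
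\end{proof}

For $0\neq f\in\n$, write
\[
\psi_f(t)=h_f(t)-t,\qquad \eps(f)=\eHK(S/f)-1.
\]
By \cite{BST13}, $h_f$ is a limit, it is continuous and concave, and $h_f'(0)=\eHK(S/f)$. Flatness of Frobenius gives $h_f(b/q)=q^{-n}\ell(S/(\n^{[q]},f^b))$. Thus $\psi_f$ is concave, vanishes at $0$ and $1$, and has $\psi_f'(0)=\eps(f)$.

Let $\mu_f$ be the measure on $(0,1]$ with $h_f(t)=\int\min(a,t)\,d\mu_f(a)$. It has mass $\eHK(S/f)$ and equals $-\psi_f''$ on $(0,1)$. It is the weak limit of the measures that put mass $q^{1-n}$ at $s/q$ for each Jordan block of size $s$ of $f$ on $S/\n^{[q]}$.

\subsection{Adding squares}

Let
\[
D(a,b,t)=\lim_{q\to\infty}q^{-2}\dim_k k[x,y]/(x^{\lceil aq\rceil},y^{\lceil bq\rceil},(x+y)^{\lceil tq\rceil}).
\]
This function is continuous and symmetric, and it equals $ab$ when $t\geq a+b$.

\begin{theorem}[Han, \cite{Han91,Mon06}]\label{han}
Suppose that $a,b,t$ satisfy the strict triangle inequalities and $a+b+t\leq2$. Then
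\[
D(a,b,t)=ab-\tfrac14(a+b-t)^2+\tfrac14\delta^2,
\]
where either $\delta=0$, or $\delta=p^{-s}\bigl(1-\|p^s(a,b,t)-w\|_1\bigr)>0$ for some integer $s\geq1$ and some $w\in\mathbb Z^3$ with odd coordinate sum.
\end{theorem}

The following rules come from the Han--Monsky calculus of Jordan blocks \cite{HM93}, whose integral form is due to Meng \cite[Theorem D]{Men25}. Sums such as $f+g$ are in disjoint sets of variables.

\begin{lemma}\label{square}
Let $f,g$ be nonzero power series without constant term.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\eps(f+g)=\int\psi_f\,d\mu_g$. In particular, $\eps(f+Q_1)=2\psi_f(\frac12)$ and $\eps(f+Q_2)=2\int_0^1\psi_f$.
\item $\psi_{f+Q_1}(t)=\psi_{f+Q_1}(1-t)$, and for $0\leq t\leq\frac12$,
\[
0\leq\psi_{f+Q_1}(t)-\int_{1/2-t}^{1/2+t}\psi_f\leq\frac{\eHK(S/f)}{8p^2}.
\]
\item If $\psi_f(t)\leq A\sin\pi t$ for $t=0,\frac1p,\dots,1$, then $\psi_{f+Q_m}(t)\leq A\rho^m\sin\pi t$ at these points. The same holds with both inequalities reversed.
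\end{enumerate}
\end{lemma}

\begin{proof}
(a) The tensor product of blocks of sizes $a$ and $b$ has $\min(a,b)$ blocks. So $1+\eps(f+g)=\int h_f\,d\mu_g$, and $\int t\,d\mu_g=1$. Moreover, $\mu_{Q_1}$ is twice the point mass at $\frac12$, and $\mu_{Q_2}=2\,dt$ because $h_{xy}=2t-t^2$.

(b) Decomposing into blocks gives $h_{f+Q_1}(t)=2\int D(a,\frac12,t)\,d\mu_f(a)$. Gorenstein duality in $k[x,y]/(x^{\lceil aq\rceil},y^q)$ gives $D(a,\frac12,1-t)=D(a,\frac12,t)+a(\frac12-t)$, whence the symmetry. For $t\leq\frac12$, Theorem \ref{han} reads
\[
2D(a,\tfrac12,t)=\int_{1/2-t}^{1/2+t}\min(a,u)\,du+\tfrac12\delta^2,
\]
and this holds with $\delta=0$ when a strict triangle inequality fails. Since $p^s/2$ is at distance $\frac12$ from $\mathbb Z$, we have $\delta\leq1/(2p)$.

(c) The blocks of $z^2$ on $k[z]/(z^p)$ have sizes $(p\pm1)/2$. Let $b<p/2$. By the Clebsch--Gordan rule \cite{HM93}, their tensor products with a block of size $b$ together have exactly one block of each size $i$ with $|i-p/2|<b$. Hence
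\[
\psi_{f+Q_1}(b/p)=\frac1p\sum_{|i-p/2|<b}\psi_f(i/p).
\]
The same sum applied to $\sin\pi t$ gives $\rho\sin(\pi b/p)$. Now use the symmetry in (b) and induction on $m$.
\end{proof}

\begin{lemma}\label{compare}
Let $\Delta(t)$ be the average of the values of $\psi_f-\psi_g$ at $t$ and $1-t$. Suppose that one of the following holds:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Delta\geq0$ on $[0,\frac12]$, and $\Delta>0$ on $[\frac14,\frac12]$;
\item $\Delta(t)>\gamma(t-\frac14)$ on $[0,\frac12]$, for some $\gamma\geq0$.
\end{enumerate}
Then $\eps(f+Q_m)>\eps(g+Q_m)$ for all $m\geq1$.
\end{lemma}

\begin{proof}
The difference is $\int\Delta\,d\kappa$, where $\kappa=-\psi_{Q_m}''$ is a symmetric measure on $(0,1)$ of mass $2\eps(Q_m)>0$. Since $\psi_{Q_1}=\min(t,1-t)$, we have $\int\min(t,1-t)\,d\kappa=\eps(Q_{m+1})$.

Next, $\eps(Q_{m+1})\geq\frac12\eps(Q_m)$. This is clear for $m=1$. For $m\geq2$, it says that $2\int_0^1\psi_{Q_{m-1}}\geq\psi_{Q_{m-1}}(\frac12)$, which follows from concavity. Therefore $\int(\min(t,1-t)-\frac14)\,d\kappa\geq0$. This settles case (ii). It also shows that $\kappa([\frac14,\frac34])>0$, which settles case (i).
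\end{proof}

\section{On the Hilbert--Kunz multiplicity of the $E_8$ singularity}\label{s2}

We first estimate the $h$-functions of the $E_8$ curve and surface. The lemmas of Section \ref{s1} then carry the estimates to all dimensions.

\subsection{The upper bound}

\begin{lemma}\label{curve}
Let $G=x^3+y^5$. Then $0\leq h_G-H_{3,5}\leq\frac1{140}$, and the difference vanishes outside $[\frac2{15},\frac8{15}]$. Moreover $h_G\leq H_{3,6}$, strictly on $[\frac14,\frac12]$.
\end{lemma}

\begin{proof}
We have $h_G(t)=15D(\frac13,\frac15,t)$. The function $H_{3,5}$ equals $3t$ for $t\leq\frac2{15}$, equals $1$ for $t\geq\frac8{15}$, and equals $1-\frac{15}4(\frac8{15}-t)^2$ in between. So $h_G=H_{3,5}+\frac{15}4\delta^2$, where $\delta$ is given by Theorem \ref{han} on the middle interval and is zero elsewhere.

The numbers $p^s/3$ and $p^s/5$ are at distance at least $\frac13$ and $\frac15$ from $\mathbb Z$, and the second distance is $\frac25$ if $p^s\in\{7,13\}$. Thus $\delta\leq 7/(15p^s)$, and $\delta\leq4/(15p^s)$ if $p^s\in\{7,13\}$. In all cases $\delta\leq\frac7{165}$, which proves the first assertion.

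For $t\leq\frac16$ we have $h_G\leq3t=H_{3,6}$ by concavity, and for $t\geq\frac12$ we have $H_{3,6}=1$. For $t=\frac12-u$ with $0\leq u\leq\frac13$, we have $H_{3,6}=1-\frac92u^2$, so
\[
H_{3,6}-h_G=\tfrac1{240}+\tfrac14u(1-3u)-\tfrac{15}4\delta^2 .
\]
We consider three ranges of $u$.
\begin{itemize}
\item For $\frac1{30}\leq u\leq\frac3{10}$, the right side is at least $\frac1{240}+\frac3{400}-\frac1{140}>0$.
\item The distance from $p^st$ to $\mathbb Z$ is at least $\frac12-p^su$, so $\delta\leq u$. This gives positivity for $u<\frac1{30}$.
\item For $u\geq\frac3{10}$, that is $\frac16\leq t\leq\frac15$, it suffices to show $\delta\leq\frac1{30}$. The bounds above give this if $p^s\geq13$. If $p^s=7$, then $7t$ is at distance at least $\frac16$ from $\mathbb Z$, so $\delta\leq\frac1{70}$. If $p^s=11$, the nearest lattice point $(4,2,2)$ has even sum and the points of odd sum are at distance at least $\frac{13}{15}$, so $\delta\leq\frac2{165}$.\qedhere
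\end{itemize}
\end{proof}

If $\sum1/m_i\leq1$, we have on $[0,1]$ the sine series
\begin{equation}\label{fourier}
H_{m_1,\dots,m_n}(t)-t=\frac2\pi\sum_{j\geq1}\frac{\sin j\pi t}{j}\prod_i\frac{\sin(j\pi/m_i)}{j\pi/m_i}.
\end{equation}

\begin{lemma}\label{surface}
Let $F=x^3+y^5+z^2$. For $0\leq t\leq\frac12$,
\[
t-\tfrac54\bigl(t+\tfrac1{30}\bigr)^3\leq\psi_F(t)\leq\tfrac13\sin\pi t.
\]
\end{lemma}

\begin{proof}
The lower bound follows from Lemma \ref{square}(b), since $1-h_G(u)\leq\frac{15}4\max(\frac8{15}-u,0)^2$.

For $t\leq\frac16$, we have $\psi_F(t)\leq t\leq\frac13\sin\pi t$ because $\eps(F)\leq1$. Let $t\geq\frac16$. By \eqref{fourier},
\[
\int_{1/2-t}^{1/2+t}(H_{3,5}(u)-u)\,du=\frac{60}{\pi^4}\sum_{j\geq1}\frac{\sin\frac{j\pi}2\sin\frac{j\pi}3\sin\frac{j\pi}5}{j^4}\sin j\pi t\leq0.3136\sin\pi t+0.0005,
\]
since only $j=1$ and odd $j\geq7$ contribute. Lemmas \ref{square}(b) and \ref{curve} now give
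\[
\psi_F(t)\leq0.3136\sin\pi t+0.0005+\frac{t+1/30}{140}+\frac3{392}\leq0.3136\sin\pi t+0.0084+\frac t{140}.
\]
Finally, $0.0084+t/140\leq0.0197\sin\pi t$ holds at $t=\frac16$ and $t=\frac12$, and hence in between by concavity.
\end{proof}

\begin{proposition}\label{upper}
For $d\geq2$, we have $\eHK(E_{8,d})\leq1+\beta_d$.
\end{proposition}

\begin{proof}
Let $\psi_d$ and $\eps_d$ refer to $F+Q_{d-2}$. We have $\eps_2\leq1\leq\beta_2$ and $\eps_3=2\psi_F(\frac12)\leq\beta_3$.

For $d\geq4$, we estimate $\eps_d=2\int_0^1\psi_{d-2}$ by the trapezoidal rule with step $1/p$. By Lemmas \ref{surface} and \ref{square}(c), the trapezoidal sum is at most
\[
\frac{\rho^{d-4}}{3p}\sum_{i=1}^{p-1}\sin\frac{\pi i}p=\frac13\rho^{d-3}\cos\theta.
\]
The error is at most $1/(8p^2)$ times the mass of $-\psi_{d-2}''$, which is $2\eps_{d-2}$. By induction,
\[
\eps_d\leq\beta_d\cos\theta+\frac{\beta_{d-2}}{2p^2}=\beta_d\bigl(\cos\theta+\tfrac12\sin^2\theta\bigr)\leq\beta_d.\qedhere
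\]
\end{proof}

\subsection{The hypersurface case}

By the splitting lemma, a singular hypersurface of dimension $d$ has an equation $g(z_1,\dots,z_r)+Q_{d+1-r}$ with $g$ of order at least three. We use the standard classification, valid for $p\geq7$ (\cite{BGS87,GK90}; see also \cite[Chapters 9 and 14]{LW12}). It says that the hypersurface is simple unless $r\geq3$, or $r=2$ and $g$ lies in $(x,y)^4$ or in $(x,y^2)^3$ for suitable coordinates $x,y$.

\begin{theorem}\label{hyp}
Theorem \ref{A} holds for hypersurfaces.
\end{theorem}

\begin{proof}
\emph{Non-simple singularities.} If $r\geq3$, semicontinuity lets us add squares and assume that $r=3$ and $g\neq0$. Then $h_g\geq H_{3,3,3}$. Averaging \eqref{fourier} at $t$ and $1-t$ keeps only the odd $j$. Using $|\sin j\pi t|\leq j\sin\pi t$, we get
\[
\frac{\psi_g(t)+\psi_g(1-t)}2\geq\frac2\pi\Bigl(\frac{3\sqrt3}{2\pi}\Bigr)^3\Bigl(1-\sum_{j\geq5\text{ odd}}j^{-3}\Bigr)\sin\pi t\geq0.35\sin\pi t.
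\]
Lemmas \ref{surface} and \ref{compare}(i) give $\eps(g+Q_{d-2})>\eps(F+Q_{d-2})$.

If $r=2$, we may again assume $g\neq0$. Then $h_g\geq H_{3,6}$ or $h_g\geq H_{4,4}$. Since $H_{4,4}=1-4(\frac12-t)^2$ for $t\leq\frac12$, we have $H_{4,4}\geq H_{3,6}$. Lemmas \ref{curve} and \ref{compare}(i) give $\eps(g+Q_{d-1})>\eps(G+Q_{d-1})$.

\emph{Simple singularities.} For transcendental $\tau$, the series $G+\tau y^4$ and $G+\tau xy^3$ have types $E_6$ and $E_7$. Likewise $x^2y+\tau y^{n-1}$, $x^2y+\tau x^2$ and $x^2+\tau y^{n+1}$ have types $D_n$, $A_\infty$ and $A_n$. By semicontinuity it remains to treat $D_\infty$.

We have $1-h_{x^2y}(t)=(1-2t)(1-t)$ for $t\leq\frac12$, and $h_{x^2y}=1$ beyond. So Lemma \ref{square}(b) gives $\psi_{x^2y+z^2}(t)\leq t-\frac12t^2-\frac23t^3+\frac3{392}$ on $[0,\frac12]$. By Lemma \ref{surface},
\begin{align*}
\psi_F-\psi_{x^2y+z^2}
&\geq\tfrac7{12}\bigl(t-\tfrac1{14}\bigr)^2\bigl(\tfrac12-t\bigr)+\tfrac{17}{420}\,t-\tfrac1{672}-\tfrac1{21600}-\tfrac3{392}
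>\tfrac1{25}\bigl(t-\tfrac14\bigr).
\end{align*}
Lemma \ref{compare}(ii) finishes the proof.
\end{proof}

\section{On the $h$-functions of triple points and of pairs of quadrics}\label{s3}

This section proves the two lower bounds that Section \ref{s4} applies at smooth points.

\subsection{Functions of order three}

\begin{proposition}\label{cubic}
Let $d\geq6$, and let $w\in k[[z_1,\dots,z_d]]$ have order at least three. Then $h_w(t)>t+\beta_d$ for $t=\frac13$ and $t=\frac12$.
\end{proposition}

\begin{proof}
We may assume $w\neq0$. By Lemma \ref{volume}(a), $\psi_w(t)\geq1-2v^{(d)}_{(d-3t)/2}-t$. This gives
\[
\begin{array}{lll}
d=6: & \psi_w(\frac13)>0.1776, & \psi_w(\frac12)>0.203;\\[2pt]
d=7: & \psi_w(\frac13)>0.146, & \psi_w(\frac23)>0.138;\\[2pt]
d=8: & \psi_w(\frac13)>0.119, & \psi_w(\frac23)>0.108.
\end{array}
\]
Concavity and \eqref{beta} settle these three dimensions. For $d=8$, concavity also gives $\psi_w\geq0.108\min(3t,1,3-3t)\geq0.1\sin\pi t$.

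For $d>8$, add $\tau(z_1^3+z_9^2+\dots+z_d^2)$ to $w$. By the splitting lemma, the result is equivalent to $w'(z_1,\dots,z_8)+Q_{d-8}$ with $w'$ of order three. Semicontinuity and Lemma \ref{square}(c) give $\psi_w\geq0.1\rho^{d-8}\sin\pi t$ at the multiples of $1/p$. Linear interpolation of $\sin\pi t$ between these points has error at most $\pi^2/(8p^2)<0.026$. So at $t=\frac13$ and $t=\frac12$, concavity gives $\psi_w\geq0.084\rho^{d-8}>\beta_8\rho^{d-8}=\beta_d$.
\end{proof}

\subsection{Pairs of functions of order two}

Let $f,g$ be general quadratic forms in $m$ variables. They are nondegenerate and simultaneously diagonalisable, and every nonzero member of their pencil has rank at least $m-1$. Put
\[
V=k[z_1,\dots,z_m]/(z_1^p,\dots,z_m^p),\qquad M=V[u_1,u_2]/(u_1^2-f,\;u_2^2-g).
\]
Then $M$ is graded Gorenstein of length $4p^m$ and socle degree $2n_0$, where $n_0=m(p-1)/2+1$. It is a module over $\Lambda=k[T_1,T_2]/(T_1^2,T_2^2)$, with $T_i$ acting as $u_i^p$. As $\Lambda$ is self-injective, we can write
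\[
M=(\text{free})\oplus N,\qquad T_1T_2N=0,
\]
as graded modules. We first locate $N$. For a single quadric, the analogous question concerns the spinor summands of Frobenius push-forwards \cite{Ach12}.

\begin{lemma}\label{window}
If $N_j\neq0$, then $|j-n_0|<2p$.
\end{lemma}

\begin{proof}
\emph{Step 1: a graded Jordan block of size $s<p$ of a nondegenerate quadric on $V$ starts in degree $n_0-s$.} Equivalently, it is centred in the middle degree. This is clear for $m=1$, so it suffices to check that tensor products preserve the property. A block of size $p$ only produces blocks of size $p$.

For $a\leq b<p$, the blocks of $x+y$ on $k[x,y]/(x^a,y^b)$ start in the degrees $0,\dots,a-1$ and end in the degrees $b-1,\dots,a+b-2$. Those of size less than $p$ have sizes $b-a+1,b-a+3,\dots$, each occurring once \cite{HM93}. The first must run from $a-1$ to $b-1$, the second then from $a-2$ to $b$, and so on. So they are centred.

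It follows that for a quadric of rank $m-1$, such a block starts in degree at least $n_0-s-(p-1)/2$.

\emph{Step 2: a family of complexes.} For $(a:b)\in\mathbb P^1$, put $\alpha_\pm=au_1\pm bu_2$ and $Q=a^2f-b^2g$. Let $\widetilde M=V[u_1,u_2]/(\alpha_+\alpha_--Q)$. The product $\alpha_+^p\alpha_-^p$ kills $\widetilde M$ and $M$; write $\mathcal H_\pm=\ker\alpha_\pm^p/\operatorname{im}\alpha_\mp^p$.

A block of $Q$ of size $s$ contributes to $\widetilde M$ a shifted copy of $k[u_1,u_2]/(\alpha_+\alpha_-)^s$. This has no homology if $s=p$. If $s<p$ and $ab\neq0$, then $\ker\alpha_\pm^p=(\alpha_\mp^s)$, so its homology begins at least $s$ degrees above its generator. If $ab=0$, then $Q$ is nondegenerate. By Step 1, $\mathcal H_\pm(\widetilde M)$ lies in degrees greater than $n_0-p$ for every $(a:b)$, and in degrees at least $n_0$ for general $(a:b)$.

Now $M$ is the quotient of $\widetilde M$ by a nonzerodivisor of degree two. By the long exact sequence, $\mathcal H_+(M)_j\neq0$ implies $\mathcal H_+(\widetilde M)_j\neq0$ or $\mathcal H_-(\widetilde M)_{j+p-2}\neq0$. So $\mathcal H_+(N)$ lies in degrees greater than $n_0-2p$ for every $(a:b)$, and greater than $n_0-p$ for general $(a:b)$.

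\emph{Step 3: conclusion.} Let $j$ be the lowest degree of $N$. If some $\alpha_+^p=a^pT_1+b^pT_2$ has a kernel on $N_j$, then $\mathcal H_+(N)_j\neq0$, so $j>n_0-2p$. Otherwise every member of this pencil is injective on $N_j$. A pencil of square matrices has a singular member, so $\dim(T_1N_j+T_2N_j)>\dim N_j$. The space $T_1N_j+T_2N_j$ is killed by $T_1$ and $T_2$. Hence $\mathcal H_+(N)_{j+p}\neq0$ for all $(a:b)$, and again $j>n_0-2p$.

Finally, $M$ is self-dual, so by Krull--Schmidt the Hilbert function of $N$ is symmetric about $n_0$.
\end{proof}

\begin{lemma}\label{count}
If $m\geq6$, then $\dim N/(4p^m)\geq\frac3{10}(m+1)\rho^{m-2}$.
\end{lemma}

\begin{proof}
Let $l$ run over the odd integers in $(0,2p)$, and define an even function on $\mathbb Z$ by
\[
\chi(j)=-\frac1{p^2}\sum_l\frac{d}{dx}\bigl(\cos2jx\cot x\bigr)\Big|_{x=l\theta}.
\]
Since $\cos^2px$ has double zeros at the points $l\theta$, we have
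\begin{equation}\label{rec}
\chi(j-p)+2\chi(j)+\chi(j+p)=0.
\end{equation}
For $|j|<p$, the $\pi$-periodic function $\cos2jx\cot x/\cos^2px$ tends to zero as $|\operatorname{Im}x|\to\infty$, so its residues in a period sum to zero. The residue at $0$ is $1$, and the others sum to $-\chi(j)$. Thus $\chi(j)=1$ for $|j|<p$. By \eqref{rec}, $\chi(\pm p)=-1$, and $\chi(j)=-3$ for $p<|j|<2p$.

Relation \eqref{rec} says that $\chi$ annihilates the Hilbert function of every graded free $\Lambda$-module. By Lemma \ref{window},
\[
\dim N\geq\sum_j\chi(j)\dim N_{n_0+j}=\sum_j\chi(j)\dim M_{n_0+j}.
\]
The Hilbert series of $M$ gives $\sum_j\dim M_{n_0+j}\cos2jx=4\cos^2x\,(\sin px/\sin x)^m$. Substituting, and pairing $l$ with $2p-l$, we obtain
\[
\frac{\dim N}{4p^m}\geq\frac2{p^{m+2}}\sum_{\substack{0<l<p\\ l\text{ odd}}}(-1)^{m(l-1)/2}\left(\frac{(m+1)\cos^4l\theta}{\sin^{m+2}l\theta}+\frac{3\cos^2l\theta}{\sin^ml\theta}\right).
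\]
The terms decrease in absolute value, and they are all positive or alternate in sign. The second is at most $(\sin\theta/\sin3\theta)^m<2.8^{-6}<0.003$ times the first in absolute value. So the right side is at least $1.99(m+1)\rho^{m+2}\cos^4\theta$. Finally, $1.99\cdot0.6258^4>0.3$.
\end{proof}

\begin{proposition}\label{pair}
Let $m\geq6$, and let $f,g\in k[[z_1,\dots,z_m]]$ be any series of order at least two. Then
\[
h_{f,g}(\tfrac12)\geq\tfrac14+\tfrac3{40}(m+1)\rho^{m-2}.
\]
\end{proposition}

\begin{proof}
By semicontinuity, we may assume that the quadratic parts of $f,g$ are general. The ring $T=k[[z,u_1,u_2]]/(u_1^2-f,u_2^2-g)$ has the basis $1,u_1,u_2,u_1u_2$ over $k[[z]]$, and computing in this basis shows that $\eHK(T)=4h_{f,g}(\frac12)$.

We recall why $T$ depends only on the quadratic parts. Write the two initial forms as $F_1=\sum a_ix_i^2$ and $F_2=\sum b_ix_i^2$ in $m+2$ variables, with the vectors $(a_i,b_i)$ pairwise independent. The submodule of $k[x]^2$ generated by the vectors $x_i(a_i,b_i)$ and by $(F_1,F_2)k[x]^2$ contains $x_ix_jk[x]^2$ for $i\neq j$. It therefore contains all vectors of degree at least three. So the higher terms can be removed degree by degree, by changing coordinates and generators. We may thus assume that $f,g$ are general quadratic forms.

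Let $V_q=k[z]/(z_1^q,\dots,z_m^q)$, and let $r(i,j)$ be the rank of $f^ig^j$ on it. Put $b=(q+1)/2$, and let $T_1,T_2\in\Lambda$ act as $f^b,g^b$. Then $V_q=\Lambda^{r(b,b)}\oplus N'$ with $T_1T_2N'=0$. The top and the socle of $N'$ have total dimension at least $\dim N'$. The top and the socle of $V_q$ over $\Lambda$ have the same dimension, by Gorenstein duality. Therefore
\[
\dim V_q/(f^b,g^b)\geq\tfrac12q^m-r(b,b).
\]
The function $r$ is decreasing and convex in each variable. So $r(b,b)$ is at most the average of its four values at $\frac qp(\frac{p\pm1}2,\frac{p\pm1}2)$. By flatness of Frobenius, their sum is $(q/p)^m$ times the sum of the four ranks of $f^{(p\pm1)/2}g^{(p\pm1)/2}$ on $V$. The latter sum is the rank of $u_1^pu_2^p$ on $M$, namely $p^m-\frac14\dim N$. Hence $h_{f,g}(\frac12)\geq\frac14+\dim N/(16p^m)$, and Lemma \ref{count} applies.
\end{proof}

\section{Rings of dimension at least six}\label{s4}

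In this section $(R,\m,k)$ is a complete local domain of dimension $d$ and multiplicity $e$, with $k$ algebraically closed. We prove the following.

\begin{theorem}\label{high}
If $d\geq6$ and $e\geq4$, then $\eHK(R)>1+\beta_d$.
\end{theorem}

\subsection{Two lower bounds}

The first bound uses smooth curves through the closed point.

\begin{proposition}\label{curves}
Let $\p_0,\dots,\p_c$ be primes such that each $R/\p_i$ is a discrete valuation ring. Let $\nu_1,\dots,\nu_c\in\p_0$ satisfy $\m=\p_i+(\nu_i)$ and $\nu_1,\dots,\nu_{i-1}\in\p_i$ for $1\leq i\leq c$. Then
\[
\eHK(R)-1\geq h_{\nu_1,\dots,\nu_c}(\tfrac12)-2^{-c},
\]
where $h$ is computed in $R_{\p_0}$.
\end{proposition}

\begin{proof}
Let $b=(q+1)/2$ and $L_i=\ell(R/(\m^{[q]},\nu_1^b,\dots,\nu_i^b))$. For $i\geq1$, the module $N=R/(\p_i^{[q]},\nu_1^b,\dots,\nu_{i-1}^b)$ is finite over $k[[\nu_i]]$. Its rank is $\ell(N_{\p_i})$, which is at least $q^{d-1}(b/q)^{i-1}$ by \eqref{trivial}. Hence
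\[
L_{i-1}-L_i=\ell(N/\nu_i^qN)-\ell(N/\nu_i^bN)\geq(q-b)\,q^{d-1}(b/q)^{i-1}.
\]
Summing gives $L_0-L_c\geq q^d(1-(b/q)^c)$. The same rank argument along $\p_0$ gives
\[
L_c\geq q\,\ell\bigl(R_{\p_0}/(\p_0^{[q]},\nu_1^b,\dots,\nu_c^b)\bigr).
\]
Add the two inequalities and divide by $q^d$.
\end{proof}

The second bound spreads the closed point over several nearby points. Let $O=k[[\tau]]$, with fraction field $K$ and absolute value $|\cdot|$. For a vector or a polynomial, $|\cdot|$ is the maximum over its coefficients. A \emph{point} is a local $k$-algebra map $P:R\to O$, and we write $f(P)$ for the image of $f$. We replace $O$ by a finite extension whenever needed. A point extends to $R[[\tau]]\to O$, whose kernel $\mathfrak P$ has height $d$. We write $h^P$ for the function $h$ computed in $R[[\tau]]_{\mathfrak P}$.

\begin{proposition}\label{split}
Let an ideal $\mathcal J$ and elements $w_1,\dots,w_c$ of $R[[\tau]]$ vanish at the distinct points $P_1,\dots,P_n$. Suppose that $w_j\equiv\zeta_j^r \pmod\tau$, where $\zeta_1,\dots,\zeta_c\in R$ generate $\m$ together with the reduction of $\mathcal J$. Then
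\[
\eHK(R)\geq\sum_{i=1}^n h^{P_i}_{w_1,\dots,w_c}(1/r),
\]
and each summand is at least $r^{-c}$.
\end{proposition}

\begin{proof}
Let $N$ be the quotient of $R[[\tau]]$ by $\mathcal J^{[q]}$ and the elements $w_j^{\lfloor q/r\rfloor}$. Then $N/\tau N$ is a quotient of $R/\m^{[q]}$. So $N$ is finite over $O$, of rank at most $\ell(R/\m^{[q]})$. This rank is at least $\sum_i\ell(N_{\mathfrak P_i})$, and $\mathcal J^{[q]}\subseteq\mathfrak P_i^{[q]}$. The last assertion is \eqref{trivial}.
\end{proof}

\subsection{The fibre of a general projection}

Let $z=(x_1,\dots,x_d,y_1,y_2,\dots)$ be a general system of generators of $\m$. Put $A=k[[x]]$, and let $L$ be the fraction field of $R$. Then $(x)$ is a reduction of $\m$, and $R$ is finite of rank $e$ over $A$.

The $L$-vector space $\Omega_{L/k}$ has dimension $d$. For each of the finitely many Rees valuation rings $W$ of $\m$, the differentials of the generators of $\m$ span a $W$-lattice in it. By generality, $dx_1,\dots,dx_d$ is a basis of each of these lattices. So $L$ is separable over $\operatorname{Frac}A$, and $R_b$ is \'etale over $A_b$ for some $0\neq b\in A$. Moreover, each derivative $\varphi=\partial y_j/\partial x_i\in R_b$ lies in every $W$. The rings $W$ are exactly the extensions to $L$ of the ring of the order valuation of $A$. Hence $\varphi$ satisfies an equation
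\begin{equation}\label{integral}
b_0\varphi^n+b_1\varphi^{n-1}+\dots+b_n=0,\qquad b_l\in A,\quad b_0\neq0,\quad \operatorname{ord}b_l\geq\operatorname{ord}b_0.
\end{equation}

Choose $\omega\in k^d\setminus\{0\}$ at which the initial forms of $b$ and of all these $b_0$ are nonzero. For a suitable finite extension $O$ of $k[[t]]$, there are exactly $e$ points with $x(P)=t\omega$. We call them \emph{the fibre}. They satisfy $|y(P)|\leq|t|$, since $(x)$ is a reduction of $\m$.

Put $\xi=x-t\omega$. At a point $P$ of the fibre, the completion of $R[[\tau]]_{\mathfrak P}$ is $K[[\xi]]$. We expand
\[
y_j=y_j(P)+\lambda_j(\xi)+\sigma_j(\xi)+(\text{order}\geq3),
\]
with $\lambda_j$ linear and $\sigma_j$ quadratic. Evaluating \eqref{integral} at $P$ shows that $|\lambda_j|\leq1$. So the \emph{tangent functions} at $P$,
\[
\nu_j=y_j-y_j(P)-\lambda_j(\xi),
\]
belong to $R[[\tau]]$. Their reductions modulo $\tau$ are linear forms in $z$. They cut out a $d$-dimensional $k$-vector space $\overline T_P$, on which $x$ is a coordinate system.

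\begin{lemma}\label{dichotomy}
At least one of the following holds.
\begin{enumerate}[label=\textup{(\Roman*)}]
\item There are a point $P$ of the fibre, a point $P'\neq P$ and an index $j$ such that $\delta=\nu_j(P')$ satisfies $|\delta|=|z(P')-z(P)|$ and $|\delta\sigma_j|<1$.
\item All points of the fibre are defined over $k[[t]]$, the $e$ vectors $\bar y(P)=(y(P)/t\bmod t)$ are distinct, and $|t\sigma_j|\leq1$ for all $P$ and $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $P$ in the fibre, and choose $\varpi\in O$ with $|\varpi|=\min(|t|,1/\max_j|\sigma_j|)$. Put $Z=(z-z(P))/\varpi$ and $X=\xi/\varpi$. Let $C$ be the completion of the excellent domain $R[[\tau]][Z]$ at the maximal ideal $(\tau,Z)$. It is reduced and equidimensional of dimension $d+1$.

Choose a tuple $Z'$ of $d$ general $k$-linear forms in $Z$. They form a system of parameters of $C/\tau C$ and are independent on $\overline T_P$. Thus $C$ is finite and torsion-free over $O[[Z']]$. Also, the linear part of the expansion of $Z'$ in terms of $X$ lies in $\mathrm{GL}_d(O)$.

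Suppose that $C$ has rank at least two. Then the $K$-algebra $(C/Z'C)\otimes_OK$ has dimension at least two. Its factor at $Z=0$ is $K$, because $Z'$ is a regular system of parameters at $P$. Another factor gives a point $P'\neq P$ with $|Z(P')|<1$ and $Z'(P')=0$. The direction of $z(P')-z(P)$, reduced modulo the maximal ideal, is killed by $Z'$ and so is not in $\overline T_P$. Hence $|\nu_j(P')|=|z(P')-z(P)|<|\varpi|$ for some $j$, and (I) holds.

Suppose instead that the rank is one for every $P$. By normality, $C=O[[Z']]=O[[X]]$. So each $(y_j-y_j(P))/\varpi$ lies in $O[[X]]$, and so do its partial derivatives, which are the functions $\varphi=\partial y_j/\partial x_i$.

We claim that $|\varpi|=|t|$. If $|\varpi|<|t|$, then each $b_l(t\omega+\varpi X)/t^{\operatorname{ord}b_0}$ is constant modulo $\tau$, and the constant is nonzero for $l=0$. By \eqref{integral}, the reduction of $\varphi$ in $k[[X]]$ is algebraic over $k$, hence constant. The linear term of $\varphi$ is $\varpi\,(\partial_i\sigma_j)(X)$. As $p\neq2$, we get $|\varpi\sigma_j|<1$ for all $j$, contrary to the choice of $\varpi$. This proves the claim, and with it $|t\sigma_j|\leq1$.

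A point $P'$ of the fibre with $|y(P')-y(P)|<|t|$ extends to a local map $C=O[[X]]\to O$ with $X\mapsto0$, so it equals $P$. Thus the residues of the vectors $y(P)/t$ are distinct. The Galois group of $k((t))$ preserves residues, so it fixes every point of the fibre. This gives (II).
\end{proof}

\subsection{The main inequality}

\begin{proof}[Proof of Theorem \ref{high}]
If (I) holds we are in Case 1 below. If (II) holds, we take $O=k[[t]]$ and choose four points of the fibre. Cases 2--4 cover the possible positions of their vectors $\bar y(P)$.

\smallskip
\emph{Case 1: two close points.} With the notation of (I), put $\nu=\nu_j$ and $\sigma=\sigma_j$, and let $\gamma=\sigma(\xi(P'))/\delta$. Then $|\gamma|<1$. The function
\[
w=(1-\gamma)\nu^2-\delta\nu+\delta\sigma(\xi)
\]
vanishes at $P'$, has order at least three at $P$, and is congruent to $\nu^2$ modulo $\tau$. Let $\mathcal J$ be generated by the $O$-linear forms in $z-z(P)$ that vanish at $P'$. Since $|\nu(P')|=|z(P')-z(P)|$, their reductions generate $\m$ together with that of $\nu$. Propositions \ref{split} and \ref{cubic} give
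\[
\eHK(R)\geq h^P_w(\tfrac12)+\tfrac12>1+\beta_d.
\]

\emph{Case 2: three collinear points $P_1,P_2,P_3$.} Put $\eta_j=y_j-y_j(P_1)$. After a linear change of $y$, the values $\eta_1(P_i)/t$ have distinct residues, and $\eta_j(P_i)\in t^2O$ for $j\geq2$. By interpolation, for $j\geq2$ there is $B_j\in O[Y]$ of degree at most two such that $\eta_j-t^2B_j(\eta_1/t)$ vanishes at the three points. These functions lie in $R[[t]]$. Let $\mathcal J$ be generated by them and by $\xi$.

Let $\nu_1$ and $\sigma_1$ be taken at $P_1$, and put $\delta_i=\nu_1(P_i)\in tO$. The function
\[
w=\nu_1(\nu_1-\delta_2)(\nu_1-\delta_3)-\delta_2\delta_3\,\sigma_1(\xi)
\]
vanishes at the three points and has order at least three at $P_1$. It is congruent to $\nu_1^3$ modulo $t$, because $|t\sigma_1|\leq1$. Propositions \ref{split} and \ref{cubic} give
\[
\eHK(R)\geq h^{P_1}_w(\tfrac13)+\tfrac23>1+\beta_d.
\]

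\emph{Case 3: four coplanar points $P_1,\dots,P_4$, no three collinear.} Put $\eta_j=y_j-y_j(P_1)$ and $Y_j=\eta_j/t$. We may assume that $\eta_j(P_i)\in t^2O$ for $j\geq3$. By Nakayama's lemma, evaluation at the four points is a surjection $O[Y_1,Y_2]_{\leq2}\to O^4$. As in Case 2, let $\mathcal J$ be generated by $\xi$ and by functions $\eta_j-t^2B_j(Y_1,Y_2)$, $j\geq3$, that vanish at the four points.

The kernel of the evaluation map reduces to the pencil of conics through four affine points. This pencil has no base point at infinity. Its quadratic parts therefore form a pencil of binary forms without common zero, and such a pencil is spanned by two squares. After a linear change of $y_1,y_2$, we obtain $C_1,C_2$ in the kernel with $t^2C_j(Y_1,Y_2)\equiv\eta_j^2\pmod t$.

Some two of the points, say $P$ and $P'$, have different residues of $Y_1$ and different residues of $Y_2$. Otherwise all four would lie on a line. Since the $\lambda_j$ are integral, the linear terms of $t^2C_j$ at $P$ and $P'$ have coefficients in $tO$. As $\eta_j(P)-\eta_j(P')$ generates $tO$, we can solve for $O$-linear forms $\alpha_j,\alpha_j'$ in $\xi$ such that
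\[
w_j=t^2C_j+2\eta_j\alpha_j+\alpha_j^2+t\alpha_j'\qquad(j=1,2)
\]
has order at least two at both $P$ and $P'$. Each $w_j$ vanishes at the four points, and $w_j\equiv(\eta_j+\alpha_j)^2\pmod t$. Propositions \ref{split} and \ref{pair} give
\[
\eHK(R)\geq1+\tfrac3{20}(d+1)\rho^{d-2}>1+\beta_d,
\]
because $\frac3{20}\cdot7\cdot\frac2\pi>\frac23$.

\smallskip
\emph{Case 4: four affinely independent points $P_0,\dots,P_3$.} After a linear change of $x$, we may assume $\omega=(1,0,\dots,0)$. Then each $P_i:R\to k[[t]]$ is surjective; let $\p_i$ be its kernel. The completion of $R_{\p_0}$ is $k((x_1))[[x_2,\dots,x_d]]$.

Substitute $t=x_1$ in the tangent functions at $P_0$. This gives elements $\nu_j\in R$ of order at least two in $R_{\p_0}$, with $\nu_j(P_i)=y_j(P_i)-y_j(P_0)$. Put $\nu=(\nu_1,\nu_2,\nu_3)$. After a linear change of $y$, the curve $\gamma_i(t)=\nu(P_i)$ is congruent modulo $t^2$ to $t$ times the $i$-th unit vector, for $i=1,2,3$. So $\Phi(t_1,t_2,t_3)=\sum_i\gamma_i(t_i)$ is an invertible formal map. Replace $\nu$ by $\Phi^{-1}(\nu)$. The $\nu_j$ still have order at least two in $R_{\p_0}$, and now $\nu_i(P_i)=t$ and $\nu_j(P_i)=0$ for $j\neq i$.

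Proposition \ref{curves} therefore applies with $c=2$ and with $c=3$. For $d\geq9$, take $c=2$. Proposition \ref{pair}, with $m=d-1$, gives
\[
\eHK(R)-1\geq\tfrac3{40}\,d\,\rho^{d-3}>\beta_d.
\]
For $d=6,7,8$, take $c=3$. Lemma \ref{volume}(b), with $s=(d-1)/2$, gives
\[
\eHK(R)-1\geq\tfrac38-3v^{(d-1)}_{(d-3)/2}.
\]
The right side exceeds $0.189$, $0.133$ and $0.082$ respectively, and we conclude by \eqref{beta}.
\end{proof}

\section{Low dimension, low multiplicity and the classification}\label{s5}

For the remaining cases we use known estimates.

\begin{theorem}[{\cite[Theorems 2.4(iv) and 3.1, and the proof of Theorem 5.2]{AE13}}]\label{AE}
Let $R$ be a complete local domain of dimension $d$ and multiplicity $e$, with infinite residue field. Let $J$ be a minimal reduction of $\m$, with tight closure $J^*$. Then one of the following holds:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $R$ is Cohen--Macaulay of minimal multiplicity, and $\eHK(R)\geq e/2$;
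\item $\m/J^*$ is generated by $e-2$ elements, and $\eHK(R)\geq e\bigl(v^{(d)}_s-(e-2)v^{(d)}_{s-1}\bigr)$ for all rational $s\geq1$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{A}]
By Theorem \ref{hyp}, it suffices to show that a complete unmixed ring with $\eHK(R)\leq\eHK(E_{8,d})$ is a hypersurface. By Proposition \ref{upper}, $\eHK(R)\leq1+\beta_d<2$. The associativity formula and unmixedness then show that $R$ is a domain. We distinguish cases according to $e=e(R)$.

\smallskip
\emph{Multiplicity $e\geq4$.} Theorem \ref{high} gives $d\leq5$, and we are in case (b) of Theorem \ref{AE}. That bound is concave in $e$, so it is enough to evaluate it at the ends of each range in the following table.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|c|c|c}
d & s & \text{lower bound} & \text{range} & \text{at least}\\ \hline
3 & 3/2 & e(26-e)/48 & 4\leq e\leq22 & 1.83\\
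4 & 2 & e(14-e)/24 & 4\leq e\leq10 & 1.66\\
4 & 3/2 & e(79-e)/384 & 11\leq e\leq68 & 1.94\\
5 & 5/2 & e(1198-119e)/1920 & 4\leq e\leq6 & 1.50\\
5 & 2 & e(29-e)/120 & 7\leq e\leq22 & 1.28\\
5 & 3/2 & e(240-e)/3840 & 23\leq e\leq217 & 1.29
\end{array}
\]
For larger $e$ we use $\eHK(R)\geq e/d!$. By \eqref{beta}, each of these bounds exceeds $1+\beta_d$. So this case does not occur.

\smallskip
\emph{Multiplicity $e=3$.} In case (b), write $\m=J^*+(y)$ with $J=(x_1,\dots,x_d)$. The subring $R'=k[[x,y]]$ is a hypersurface, and
\[
\eHK(R)=\eHK((x,y)R)=\operatorname{rank}_{R'}(R)\cdot\eHK(R').
\]
Since $\eHK(R)<2$, the rank is one. So $R'$ has multiplicity three and $\eHK(R')=\eHK(R)$, contradicting Theorem \ref{hyp}.

In case (a), $\eHK(R)\geq\frac32$ forces $d=3$. By the Hilbert--Burch theorem, $R$ is cut out in $k[[z_1,\dots,z_5]]$ by the $2\times2$ minors of a $2\times3$ matrix with entries in the maximal ideal. By semicontinuity we may add generic linear forms to the entries. The ring then becomes $k[[Z]]/(I_2(Z),f)$, where $Z$ is a $2\times3$ matrix of variables and $f$ has generic linear part.

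Write $f=\operatorname{tr}(ZC)$, where $C$ is a $3\times2$ matrix of power series and $C(0)$ has rank two. Complete $C$ to an invertible $3\times3$ matrix $\widetilde C$. In the coordinates $Z'=Z\widetilde C$, the ideal is $(I_2(Z'),Z'_{11}+Z'_{22})$. This defines the cone over the smooth cubic surface scroll, whose Hilbert--Kunz multiplicity is $\frac74$ by \cite[Example 3.6]{WY05}. As $\frac74>1+\beta_3$, this case does not occur either.

\smallskip
\emph{Multiplicity $e\leq2$.} Case (b) would give $e=2$ and $\m=J^*$, so $\eHK(R)=2$. Hence $R$ is Cohen--Macaulay of embedding dimension $d+e-1\leq d+1$, and it is a hypersurface.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
The $A_\infty$ singularity is a power series ring in one variable over $R_{p,d-1}$, so the two have the same Hilbert--Kunz multiplicity. By semicontinuity, the values of $A_n$ and of $D_n$ are nondecreasing in $n\leq\infty$. Together with Theorem \ref{A}, this proves (3).

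For (1), it remains to show that the types $D$ and $E$ lie strictly above $A_\infty$. For them $g\in(x,y)^3$, so $1-h_g(u)\leq1-H_{3,3}(u)=\frac94\max(\frac23-u,0)^2$. Since $\psi_{x^2+z^2}=t-t^2$, Lemma \ref{square}(b) gives, on $[0,\frac12]$,
\[
\psi_{g+z^2}-\psi_{x^2+z^2}\geq t^2-\tfrac34\bigl(t+\tfrac16\bigr)^3=\tfrac34\bigl(t-\tfrac16\bigr)^2\bigl(\tfrac12-t\bigr)+\tfrac1{12}\bigl(t-\tfrac16\bigr)>\tfrac1{12}\bigl(t-\tfrac14\bigr).
\]
Lemma \ref{compare}(ii) now gives (1). The first inequality in (2) follows from (1) and the monotonicity of the $A_n$. The second is proved in \cite{CR25}.
\end{proof}

\begin{remark}
The hypothesis $p\geq7$ enters through the normal forms of the simple singularities and through the numerical estimates. For $p\leq5$ there are additional normal forms \cite{GK90}, and we make no claim in those characteristics. The hypothesis $d\geq3$ is needed because the $A_\infty$ and $D_\infty$ surfaces have Hilbert--Kunz multiplicity $2$.
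\end{remark}

\end{document}
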